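# Reputation between Patient Players with Noisy Actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Noisy monitoring lets a player profit from a reputation against a long-lived opponent, but existing results assume either that he is infinitely more patient than she is or that his own actions are observed perfectly. We drop both assumptions. In games of strictly conflicting interests, a patient player secures his highest individually rational payoff in every Nash equilibrium, provided he is at least as patient as his opponent. The bound is uniform over his discount factor and over beliefs about other stationary types. In generic games with a strong Stackelberg action and several stage equilibria, this is the only case in which a small probability of commitment to that action helps. In all the others, a folk theorem holds when the players are equally patient and both players' actions are noisy, however small the noise.

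## 1 Introduction

A player who might be committed to an action can gain by behaving as if he were. A long-lived opponent may nevertheless refuse to best respond, because she fears that an uncommitted player would punish her for it. Noise weakens this fear: threatened punishments are sometimes triggered by accident, so she can learn whether they occur. Aoyagi (1996) and Celentani, Fudenberg, Levine, and Pesendorfer (1996) use this observation to obtain strong reputation bounds. Their arguments make the reputation builder arbitrarily patient while holding his opponent's discount factor fixed, so that her learning takes a negligible share of his horizon. But rival firms or business partners often face the same interest rate, and neither observes the other's effort exactly.

With equal discount factors, the known bounds require the reputation builder's actions to be observed perfectly. Cripps, Dekel, and Pesendorfer (2005) obtain a bound under perfect monitoring for games of strictly conflicting interests, such as entry deterrence. Atakan and Ekmekci (2015) add noise to the opponent's actions and extend the bound to games with a strong Stackelberg action, including coordination games. To our knowledge, whether these bounds survive when the reputation builder's own actions are noisy has remained open. We show that the first does and the second does not.

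Section 3 proves the bound for strictly conflicting interests. It holds at every relative rate at which the players become patient, as long as the reputation builder is weakly more patient. The proof adapts one step, a regret bound, from the method by which Fudenberg and He (2026) remove an iterated limit from steady-state learning. They bound posterior-averaged regret at every history and transfer that bound to the true parameter by comparing likelihoods over epochs. Here the true parameter is the commitment type, and one of the alternatives is a strategic player.

Section 4 shows that when the opponent earns more than her minmax payoff against the commitment type, reputation can be worthless. Every interior feasible and individually rational payoff is then an equilibrium payoff if commitment is unlikely enough. Together, the two theorems classify generic games that have a strong Stackelberg action and more than one stage equilibrium.

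Fudenberg and Levine (1989, 1992) and Gossner (2011) bound the value of reputation against short-lived opponents. Schmidt (1993) treats a long-lived but much less patient opponent in games of conflicting interests. With equal discounting and perfect monitoring, Cripps and Thomas (1997) and Chan (2000) prove folk theorems, and Atakan and Ekmekci (2012) obtain a bound for stage games of perfect information. Our folk theorem is the counterpart of Chan's under two-sided noise. It needs a different construction, because no single observation can reveal a type or a deviation.

## 2 The Reputation Model

Players 1 (he) and 2 (she) play a finite stage game in periods $t=0,1,\dots$, with action sets $A_i$ and expected payoffs $g_i(a)$. Each period begins with a public lottery. The players then choose actions, and a public signal $y$ is drawn from a finite set with probability $\pi(y\mid a)$. Players observe their own actions, the lotteries, and the signals. Player $i$ maximizes normalized discounted payoff with discount factor $\delta_i\in(0,1)$.

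Normalize player 2's mixed minmax payoff to zero. Let $F$ be the feasible set, $F^*$ its individually rational part, and $\bar g_1=\max\{v_1:v\in F^*\}$. A pure action $s$ is a *strong Stackelberg action* if every best reply to it gives player 1 the payoff $\bar g_1$. The game has *strictly conflicting interests* if it has such an action and every $v\in F^*$ with $v_1=\bar g_1$ has $v_2=0$.

Player 1 is either *normal*, with the payoffs above, or a *stationary type* $\theta\in\Delta(A_1)$ who plays $\theta$ in every period. The prior gives positive probability to the normal type and probability $\mu>0$ to type $s$. It is otherwise arbitrary. Player 1's payoff always means that of the normal type.

**Assumption 1.**

1. There are nonnegative functions with $\pi(y\mid a)=\pi_1(y,a_1)\pi_2(y,a_2)$.
2. There is a realized payoff $\tilde g_2$ with $g_2(a)=\sum_y\pi(y\mid a)\tilde g_2(a_2,y)$.
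3. If $\pi(\cdot\mid\alpha_1,a_2)=\pi(\cdot\mid s,a_2)$, then $g_1(\alpha_1,a_2)\le g_1(s,a_2)$.

**Remark 1.** Part 1 holds whenever player 2's actions are public, and whenever the players generate independent signals. Part 3 rules out profitable deviations from $s$ that are statistically undetectable. All three parts hold under perfect monitoring and in extensive-form stage games with public terminal nodes. ⋄

The folk theorem uses a special case of Assumption 1.

**Assumption 2 (Two-sided noise).** The signal is $y=(y^1,y^2)$, with $\pi(y\mid a)=\pi_1(y^1\mid a_1)\pi_2(y^2\mid a_2)>0$. For each $i$, the vectors $\pi_i(\cdot\mid a_i)$, $a_i\in A_i$, are linearly independent.

For example, each player's intended action may be replaced by a uniformly random one with any probability in $(0,1)$.

## 3 A Uniform Reputation Bound

**Theorem 1.** *Suppose the game has strictly conflicting interests, with strong Stackelberg action $s$, and Assumption 1 holds. There are constants $C,\kappa$, depending only on the stage game and $\pi$, such that for every prior and all $\delta_1\ge\delta_2$, player 1's payoff in every Nash equilibrium is at least*
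$$
\bar g_1-C\mu^{-\kappa}(1-\delta_2)^{1/3}.
$$

The proof, in Appendix A, first bounds player 2's regret under her own beliefs. At any history she could switch to an experimenting policy that nearly best responds to every stationary type and nearly guarantees zero against the normal type. So she accepts losses against type $s$ only if she expects gains against the normal type.

Those gains are costly to player 1, who could imitate $s$ instead. To compare his equilibrium play with imitation, we divide play into epochs. An epoch ends when the posterior odds of the normal type have fallen by a prescribed amount. Within an epoch, a likelihood comparison shows that her gains can offset at most half of her losses against $s$. Her losses are therefore bounded by a multiple of those in later epochs, plus a small error. There are only $O(\log(1/\mu))$ epochs, whatever the discount factors.

**Remark 2 (Relation to earlier proofs).** The regret bound at every history follows Fudenberg and He (2026), and the control of the posterior weight on the truth and the likelihood comparison over epochs resemble steps in their proof. The induction over levels of reputation comes from Cripps, Dekel, and Pesendorfer (2005) and Atakan and Ekmekci (2012). In those two papers, any departure from the commitment strategy reveals that player 1 is not the commitment type. Lemma A.2 replaces that fact and allows reputation to fall while he imitates. ⋄

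**Example 1 (Entry deterrence).** A long-lived rival publicly chooses whether to enter. Staying out yields $(2,0)$. After entry the incumbent privately fights, yielding $(-1,-1)$, or accommodates, yielding $(0,1)$. The rival sees only a price, which is more likely to be low after a fight. However noisy the price, Theorem 1 gives the incumbent nearly $2$ as a common discount factor tends to one. ⋄

## 4 A Strong Stackelberg Action Is Insufficient

In this section player 1 is type $s$ with probability $\mu$ and normal otherwise. Call a stage Nash equilibrium *regular* if each player uses all of his or her pure best replies, and the indifference and adding-up conditions on the supports form nonsingular linear systems. Strict equilibria are regular, as are all equilibria of almost every game (Harsanyi, 1973).

**Theorem 2 (Folk theorem).** *Suppose Assumption 2 holds, $\delta_1=\delta_2=\delta$, and:*

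*(a) $(s,b)$ is the unique maximizer of $g_1$, $b$ is the unique best reply to $s$, and $g_2(s,b)>0$;*

*(b) there is a regular equilibrium $\alpha^*$ with $g_2(\alpha^*)\ne g_2(s,b)$, and an action $a_2^\circ$ such that $g(\alpha^*)$, $g(s,b)$, and $g(s,a_2^\circ)$ are not collinear.*

*For every $v$ in the interior of $F^*$, there are $\mu_0>0$ and $\delta_0<1$ such that $v$ is a perfect Bayesian equilibrium payoff for all $\mu\le\mu_0$ and $\delta\ge\delta_0$.*

The proof is in Appendix B. To deter player 2 from best responding, we need a threat that works even though player 1 almost always plays $s$. Noise supplies one. A slight departure from $s$ by the normal type moves beliefs slightly up or down. If her continuation loss is convex in her belief, this movement raises her expected loss.

Player 1 will carry out the threat if his payoff can be adjusted without changing hers. We show that room for such adjustments supports larger losses, and that larger losses create more room. Starting from finitely many plays of $\alpha^*$, we repeat these two steps until the losses are proportional to the horizon. The range of beliefs over which the construction works shrinks at each repetition, but by summable amounts.

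**Example 2 (Stag hunt).** Let the payoffs be

| | $b$ | $b'$ |
|---|---|---|
| $s$ | $4,4$ | $0,3$ |
| $s'$ | $3,0$ | $2,2$ |

If only player 2's actions are noisy, the result of Atakan and Ekmekci (2015) gives a patient player 1 nearly $4$ for every $\mu>0$. Now let each player's action be misreported with any probability in $(0,1/2)$. Theorem 2 applies with $\alpha^*=(s',b')$. For small $\mu$, there are equilibria in which a patient player 1 gets nearly his minmax payoff of $2$. ⋄

**Corollary 1 (Classification).** *Under Assumption 2 and equal discounting, let $\underline v_1(\mu,\delta)$ be the infimum of player 1's Nash equilibrium payoffs. The following holds for almost every stage game that has a strong Stackelberg action $s$ and more than one Nash equilibrium. If the game has strictly conflicting interests, then $\liminf_{\delta\to1}\underline v_1(\mu,\delta)\ge\bar g_1$ for every $\mu>0$. Otherwise,*
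$$
\lim_{\mu\to0}\limsup_{\delta\to1}\underline v_1(\mu,\delta)=\min\{v_1:v\in F^*\}.
$$

*Proof.* The first claim is Theorem 1. For the second, we may assume that all equilibria are regular and that each $g_i$ is injective on pure profiles. Some $v\in F^*$ has $v_1=\bar g_1$ and $v_2>0$. By convexity, $\bar g_1=\max_a g_1(a)$, and (a) follows.

Any equilibrium $\alpha^*\ne(s,b)$ uses an action $a_1\ne s$. Adding a constant to $g_2(a_1,\cdot)$ moves $g_2(\alpha^*)$ but leaves the equilibria, $g_1$, and $g(s,\cdot)$ unchanged. Condition (b) fails for at most two values of this constant, so it holds almost everywhere. Theorem 2 gives the upper bound. The lower bound holds because equilibrium payoffs are individually rational and within $O(\mu)$ of $F$. ∎

Condition (b) cannot simply be deleted, as the following analogue of a result of Chan (2000) shows. Its proof is in Appendix C.

**Proposition 1.** *Suppose Assumption 2 and condition (a) hold and $s$ is strictly dominant. For all $\mu,\delta_1,\delta_2$, every Nash equilibrium plays $(s,b)$ in every period.*

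## 5 Concluding Discussion

Our classification leaves out nongeneric games, including those with identical payoffs, and games whose unique stage equilibrium is not in a dominant action for player 1. Theorem 2 concerns commitment to the Stackelberg action. We do not know whether a history-dependent commitment type can restore a reputation bound in these games. Theorem 1 uses the fact that player 1 knows his own reputation, so an extension to private monitoring would need a further argument.

## A Proof of Theorem 1

In all the proofs, $c$ and $C$ are positive constants whose values may vary from line to line. Unless stated otherwise, they depend only on the stage game and $\pi$.

### A.1 Notation and public histories

Fix a Nash equilibrium, and let $h_t$ be the public history through the period-$t$ lottery. Write $\mathbb P_s$ and $\mathbb P_N$ for the laws of play under type $s$ and the normal type. Statements about histories hold $\mathbb P_s$-almost surely.

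By Assumption 1.1, the probability of a finite play is a product of two factors. Apart from the public history, one involves only player 1's type and actions, and the other only player 2's actions. Given $h_t$, the players' private information is therefore independent. Moreover, the law of player 2's private history does not depend on player 1's type or strategy. Let $\alpha_{2t}$ and $\alpha_{1t}$ be the conditional laws of her action and the normal type's action.

Let $z_t$ be the posterior probability of type $s$, and $L_t$ the posterior odds of the normal type against type $s$. Then $1+L_t\le1/z_t$, the process $1/z_t$ is a $\mathbb P_s$-supermartingale, and
$$
L_{t+1}=L_t\,\frac{\pi(y_t\mid\alpha_{1t},\alpha_{2t})}{\pi(y_t\mid s,\alpha_{2t})}.
$$
If $L_t=0$, set $\alpha_{1t}=s$.

Strictly conflicting interests give $\max\{v_2:v\in F,\ v_1\ge\bar g_1\}=0$. By linear programming duality, there is $\rho\ge0$ with
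$$
k(a):=\rho\,(\bar g_1-g_1(a))-g_2(a)\ge0\quad\text{for all }a.
$$
Put $m(a_2)=-g_2(s,a_2)\ge0$. Every best reply to $s$ yields $(\bar g_1,0)$, so for some $C_1\ge1$,
$$
\bar g_1-g_1(s,a_2)\le C_1m(a_2),\qquad k(s,a_2)\le C_1m(a_2).\tag{1}
$$

When we work at a given public history, we relabel its date as $0$ and condition on it. Write $\langle x\rangle=(1-\delta_1)\sum_{t\ge0}\delta_1^tx_t$, and define
$$
r=\mathbb E_s\langle m\rangle,\qquad w=\mathbb E_N\langle g_2\rangle,\qquad \varepsilon=(1-\delta_2)^{1/3}.
$$
Thus $r$ is player 2's loss against type $s$ and $w$ is her payoff against the normal type, both discounted by $\delta_1$. Set $w=0$ if $L_0=0$.

### A.2 Bayesian regret and likelihood bounds

**Lemma A.1 (Bayesian regret).** *At every history, $r\le L_0w+C\varepsilon/z_0$.*

*Proof.* We use the Exp3 policy of Auer et al. (2002). Consider $n$ rounds with $J$ actions and payoffs in $[0,1]$ that may depend on past play, where only the chosen action's payoff is observed. Exp3's expected total payoff is at least that of any fixed action minus $\sqrt{2nJ\log J}$ (Bubeck and Cesa-Bianchi, 2012, Theorem 3.1). By Assumption 1.2, player 2 can run it on her realized payoffs.

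For a stationary type $\theta$, let $g_2^*(\theta)=\max_{a_2}g_2(\theta,a_2)$. For the normal type, let $g_2^*=0$. Over $n$ periods, Exp3 earns at least $ng_2^*-C\sqrt n$ against each type. For the normal type, this follows by averaging the guarantee over her maxmin mixed action.

Restart the policy every $n=\lceil(1-\delta_2)^{-2/3}\rceil$ periods. Discounting within a block changes its total by at most $Cn^2(1-\delta_2)$. The normalized payoff against each type is therefore at least
$$
g_2^*-C\bigl(n^{-1/2}+n(1-\delta_2)\bigr)\ge g_2^*-C\varepsilon.
$$

Player 2 can switch to this policy at any public history. Let $x_t$ be the equilibrium expectation of $g_2(a_t)-g_2^*$, averaged over types. Optimality and iterated expectations give
$$
S_t:=(1-\delta_2)\sum_{j\ge0}\delta_2^jx_{t+j}\ge-C\varepsilon\quad\text{for all }t.
$$
Since $(1-\delta_2)x_t=S_t-\delta_2S_{t+1}$,
$$
\langle x\rangle=\frac{1-\delta_1}{1-\delta_2}\Bigl[S_0+(\delta_1-\delta_2)\sum_{t\ge1}\delta_1^{t-1}S_t\Bigr].
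$$
The weights are nonnegative and sum to one, so $\langle x\rangle\ge-C\varepsilon$. Type $s$ contributes $-z_0r$ to $\langle x\rangle$, and the normal type contributes $z_0L_0w$. Every other type contributes at most zero. ∎

**Lemma A.2 (Likelihood comparison).** *At every history with $L_0>0$,*
$$
L_0\bigl(\mathbb E_s\langle k\rangle-\mathbb E_N\langle k\rangle\bigr)\le C_1\mathbb E_s\bigl\langle(L_0-L_t)_+\,m(\alpha_{2t})\bigr\rangle+C\varepsilon L_0 .
$$

*Proof.* By Hoffman's (1952) bound, the distance from $\alpha_1$ to the polytope of mixtures indistinguishable from $s$ against $a_2$ is at most $C\|\pi(\cdot\mid\alpha_1,a_2)-\pi(\cdot\mid s,a_2)\|_1$. On that polytope, $k(\cdot,a_2)\ge k(s,a_2)$ by Assumptions 1.2 and 1.3. Average over $a_2$. By Assumption 1.1, the average of these norms equals
$$
d_t:=\|\pi(\cdot\mid\alpha_{1t},\alpha_{2t})-\pi(\cdot\mid s,\alpha_{2t})\|_1.
$$
Hence $k(\alpha_{1t},\alpha_{2t})\ge k(s,\alpha_{2t})-Cd_t$.

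Put $\Lambda_t=L_t/L_0$ and $\bar\Lambda_t=\min\{\Lambda_t,1\}$. Because $k\ge0$, a change of measure gives
$$
\mathbb E_Nk(a_t)\ge\mathbb E_s[\Lambda_tk(\alpha_{1t},\alpha_{2t})]\ge\mathbb E_s[\bar\Lambda_tk(s,\alpha_{2t})]-C\,\mathbb E_s[\bar\Lambda_td_t].\tag{2}
$$

Any probability vectors $p,q$ satisfy $\sum_y\sqrt{p_yq_y}\le1-\|p-q\|_1^2/8$. Thus
$$
\mathbb E_s[\sqrt{\Lambda_{t+1}}\mid h_t]\le\sqrt{\Lambda_t}\,(1-d_t^2/8),
$$
and summing gives $\mathbb E_s\sum_t\sqrt{\Lambda_t}\,d_t^2\le8$. Since $\bar\Lambda_t^2\le\sqrt{\Lambda_t}$, Cauchy–Schwarz yields
$$
\mathbb E_s\langle\bar\Lambda_td_t\rangle\le\sqrt{8(1-\delta_1)}\le C\varepsilon.
$$
Take the discounted sum of (2), subtract it from $\mathbb E_s\langle k\rangle$, and apply (1). ∎

### A.3 Combining the bounds

**Step 1: Imitation.** At any history with $L_0>0$, the normal type can switch permanently to $s$. This earns $\mathbb E_s\langle g_1\rangle$, so $\mathbb E_N\langle g_1\rangle\ge\mathbb E_s\langle g_1\rangle$. By the definition of $k$,
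$$
r+w\le\mathbb E_s\langle k\rangle-\mathbb E_N\langle k\rangle.
$$
Lemmas A.1 and A.2, with $L_0\le1/z_0$, now give
$$
(1+L_0)\,r\le C_1\mathbb E_s\bigl\langle(L_0-L_t)_+m(\alpha_{2t})\bigr\rangle+C\varepsilon/z_0.\tag{3}
$$
If $L_0=0$, this is Lemma A.1.

**Step 2: One epoch.** End the epoch at the first time $\tau$ with
$$
1+L_\tau\le\Bigl(1-\frac1{2C_1}\Bigr)(1+L_0).
$$
Before $\tau$, we have $C_1(L_0-L_t)_+\le(1+L_0)/2$. Afterward, $(L_0-L_t)_+\le1+L_0$. Writing $r_\tau$ for the value of $r$ at $h_\tau$, (3) implies
$$
r\le2C_1\,\mathbb E_s[r_\tau\mathbf 1\{\tau<\infty\}]+2C\varepsilon/z_0.\tag{4}
$$

**Step 3: Iterating over epochs.** Start at the initial history, where $1+L_0\le1/\mu$. Because $1+L_t\ge1$, at most $J=\lfloor2C_1\log(1/\mu)\rfloor$ epochs can end. If $\tau_j$ is the end of the $j$th, optional stopping gives $\mathbb E_s[\mathbf 1\{\tau_j<\infty\}/z_{\tau_j}]\le1/\mu$. Iterating (4),
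$$
r\le\frac{2C\varepsilon}{\mu}\sum_{j=0}^J(2C_1)^j\le C\varepsilon\mu^{-\kappa},\qquad\kappa=1+2C_1\log(2C_1).
$$
By (1), imitating $s$ from the start earns at least $\bar g_1-C_1r$. ∎

## B Proof of Theorem 2

Lemmas B.1–B.4 construct an open set of equilibrium payoffs. The last subsection expands it to the interior of $F^*$.

### B.1 Notation, accounts, and phases

Let $H=1/(1-\delta)\ge2$, and define losses by $\ell(a)=g(s,b)-g(a)$. Let $\alpha_2^\circ$ put a small positive probability on $a_2^\circ$ and the rest on $b$, so that $s$ is a best reply to it. Rescale each player's payoffs so that $\ell(s,\alpha_2^\circ)=(1,1)$. By making that probability small enough, we may assume that player 2's loss from being minmaxed is at least $2$. By (a) and (b), $\ell^*=\ell(\alpha^*)$ satisfies
$$
\ell_1^*>0,\qquad\ell_2^*\ne0,\qquad\ell_1^*\ne\ell_2^*.
$$

Let $z$ be the probability of type $s$. A small $z$ perturbs only player 2's payoffs in the one-shot game. By regularity, there is $\zeta_0\in(0,1/2]$ such that for $z\le\zeta_0$ this game has an equilibrium $\alpha^z$ in which she plays $\alpha_2^*$. Its loss vector satisfies $\ell_1^z=\ell_1^*$, and $\ell_2^z\to\ell_2^*$ as $z\to0$.

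Let $\mathcal E(z)$ be the set of *total*, unnormalized, discounted loss vectors of perfect Bayesian equilibria in public strategies with prior $z$. It is convex and contains $0$. A set is *available below* $\zeta$ if it lies in $\mathcal E(z)$ for all $z\in(0,\zeta]$. Probabilities refer to player 2's beliefs unless stated otherwise.

**Beliefs.** Only $y^1$ moves beliefs, so player 2 cannot affect them. They form a martingale with $z_{t+1}\le\Gamma z_t$, where $\Gamma$ is the largest likelihood ratio of $\pi_1$. Fix $s'\ne s$. If the normal type plays $(1-\chi)s+\chi s'$, the next belief satisfies
$$
z'-z=\chi z(1-z)\,\frac{\pi_1(y^1\mid s)-\pi_1(y^1\mid s')}{\mathbb P(y^1)}.
$$
So there is a signal $y^-$, of probability at least $c$, such that for $z\le1/2$,
$$
|z'-z|\le\Gamma\chi z\ \text{ always},\qquad z'-z\le-c\chi z\ \text{ after }y^-.\tag{5}
$$

**Accounts.** By linear independence, there is a function $\phi(y^i)$ with $|\phi|\le C$ whose mean under each action of player $i$ is that action's stage loss, given the opponent's expected play. To *run an account* for $i$ is to update $i$'s promised loss by
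$$
X_i'=(X_i-\phi(y^i))/\delta.
$$
If the final balance is honored, $i$ is indifferent among all actions and $X_i$ is $i$'s loss. A balance of size $O(H)$ moves by $O(1)$ per period. Keeping the informed player indifferent while beliefs split is familiar from Hart (1985).

In a *pooling period*, the players use $(s,\alpha_2^\circ)$ and we run an account for player 2. Beliefs do not move, and $s$ is optimal because continuation play will not depend on $y^1$. Player 2 plays *myopically* if she chooses a static best reply given her belief. This is optimal when her continuation loss does not depend on $y^2$.

**Phases.** A *phase* specifies public play up to a stopping time $\tau$, together with terminal loss vectors, such that no deviation in the stopped game is profitable. If its terminal vectors lie in $\mathcal E(z_\tau)$, its value lies in $\mathcal E(z)$.

More generally, let $W(z)$ be uniformly bounded sets. Suppose each point of $W(z)$ is the value of a phase whose terminal vectors either lie in $\mathcal E(z_\tau)$, or lie in $W(z_\tau)$ and are reached at $\tau\ge1$. Concatenating the phases and applying the one-shot deviation principle gives $W(z)\subseteq\mathcal E(z)$. This is the self-generation argument of Abreu, Pearce, and Stacchetti (1990).

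A *shelf* with center $Q$ and half-width $w$ is the segment $\{Q+(x,0):|x|\le w\}$. Along a shelf, player 1's loss varies while player 2's stays fixed.

### B.2 Constructing an open set of payoffs

**Lemma B.1 (A first shelf).** *For every large integer $n$, there are $\zeta>0$ and a shelf with $|Q|\le Cn$ and $w\ge cn$ that is available below $\zeta$ for all $\delta$ close to one.*

*Proof.* For $z\le\zeta_0\Gamma^{-n}$, play $\alpha^{z_t}$ for $n$ periods and $(s,b)$ thereafter. This is an equilibrium, because neither player can affect his or her own continuation loss. Its loss vector $e$ tends to $n\ell^*$ as $(z,\delta)\to(0,1)$.

Precede this with $j$ pooling periods, starting player 2's account at $n\ell_2^*/2$. If $j\le cn$ for a small $c$, the balance stays between $n\ell_2^*/4$ and $3n\ell_2^*/4$. End at the point of $[0,e]$ whose second coordinate is the balance.

The value of this phase is $\sum_{t<j}\delta^t(1,1)$ plus a multiple of $e$, and its second coordinate is $n\ell_2^*/2$. Its first coordinate therefore tends to
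$$
n\ell_1^*/2+j\,(1-\ell_1^*/\ell_2^*).
$$
Take $j=0$ and $j=\lfloor cn\rfloor$. The middle half of the segment between the two limits is the required shelf. ∎

**Lemma B.2 (From width to height).** *There are constants $c_0,C_0,M_0$ with the following property. Suppose a shelf with center $|Q|\le H/8$ and half-width $w$ is available below $\zeta\le\zeta_0$. Let*
$$
M_0\le M\le\min\{c_0w^2,H/8\},\qquad C_0/\sqrt M\le\epsilon<1.
$$
*Then the points of the segment from $Q$ to $(H,H)$ with second coordinate at most $Q_2+M\epsilon^2/4$ are available below $(1-\epsilon)\zeta$.*

*Proof.* Use the coordinates
$$
x=X_2-Q_2,\qquad d=X_1-Q_1-\frac{H-Q_1}{H-Q_2}\,x.
$$
The affine function $d$ vanishes at $Q$ and at $(H,H)$. We choose large constants $K$, $C_2$, and $M_0$, in that order, and then choose $c_0$ small. Put $\Delta=C_2/\sqrt M$, and for $z\le\zeta$ define
$$
f(z)=M(1-\Gamma\Delta-z/\zeta)_+^2,\qquad W(z)=\{0\le x\le f(z),\ |d|\le w/2\}.
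$$
It suffices to show that $W(z)\subseteq\mathcal E(z)$ and take $C_0=2\Gamma C_2$. If $f(z)=0$, then $W(z)$ lies in the shelf. So assume $f(z)>0$.

**Step 1: A threat.** We construct a phase of at least one period that ends in $W(z_\tau)$ and has value $x\ge f(z)+K$, $d=0$. In it, player 2 plays myopically, her terminal loss is $Q_2+f(z_\tau)$, and we run an account for player 1.

First suppose $z\ge\Delta\zeta$. The phase lasts one period, in which the normal type plays $s'$ with probability $\chi=\Delta\zeta/z$ and $s$ otherwise. By (5), $|z'-z|\le\Gamma\Delta\zeta$, so $z'\le\zeta$. For $u>0$ and all $\xi$,
$$
(u+\xi)_+^2\ge u^2+2u\xi+\xi_+^2.
$$
The martingale property and (5) therefore give $\mathbb Ef(z')\ge f(z)+cM\Delta^2$. The stage loss and discounting change her value by at most $C$. Hence $x\ge f(z)+cC_2^2-C\ge f(z)+K$ when $C_2$ is large.

Next suppose $z<\Delta\zeta$. The normal type minmaxes her for $n=\lceil3K\rceil$ periods. Beliefs stay below $\Gamma^n\Delta\zeta$. For large $M_0$, this bound is less than $\zeta$, her stage loss is at least $1$, and $H\ge2n$. By convexity $\mathbb Ef(z_n)\ge f(z)$, so
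$$
x\ge f(z)+(1-\delta^n)\bigl(H-Q_2-f(z)\bigr)\ge f(z)+3n/8\ge f(z)+K.
$$

In both cases $|z_\tau-z|\le C\Delta\zeta$. Since $f$ is $2M/\zeta$-Lipschitz, her initial and terminal losses differ by at most $C\sqrt M$. Start player 1's account at the level that makes $d=0$. It moves by at most $C$ during the phase. Every terminal vector thus has $|d|\le C\sqrt M$, which is at most $w/2$ when $c_0$ is small.

A public lottery between this phase and $Q$ gives a *threat* with $x=f(z)+K$ exactly and $d=0$.

**Step 2: Pooling under the threat.** Fix a target $(x_0,d_0)\in W(z)$, and play pooling periods starting from the balance $X_2=Q_2+x_0$. For large $M_0$, balances with $0\le x\le f(z)+K$ satisfy $|X_2|\le H/2$. Their increments are bounded by a constant $B$ that does not depend on $K$. The mean increment is $((1-\delta)X_2-1)/\delta\le-1/2$.

Stop at the first time $\tau\ge0$ at which $x\notin(B,f(z)+K-B)$. Then use the threat with probability $x/(f(z)+K)$, and otherwise move to a fixed point of the shelf. This honors her balance.

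By Hoeffding's lemma, $\exp(x_t/B^2)$ is a supermartingale. The probability of the threat is therefore at most
$$
\frac BK+e^{-(K-B)/B^2},
$$
which is at most $1/4$ for large $K$.

Let $q=\mathbb E[\delta^\tau\mathbf 1\{\text{shelf}\}]$. The value of the phase is $\mathbb E[(1-\delta^\tau)(H,H)+\delta^\tau X_\tau]$. Its second coordinate gives
$$
H-Q_2-x_0\le(q+1/4)(H-Q_2).
$$
Since $x_0\le H/8$ and $H-Q_2\ge7H/8$, we get $q\ge1/2$. The $d$-coordinate of the value is $q$ times that of the chosen shelf point. Choosing the shelf point with $d=d_0/q\in[-w,w]$ delivers the target. Self-generation completes the proof. ∎

**Lemma B.3 (From height to width).** *After reducing $\zeta_0$ if necessary, there are constants $\eta_0\in(0,1/2)$ and $C_3\ge1$ with the following property. Let $\epsilon\in(0,1)$ and $e^{C_3/\epsilon}\le S\le\eta_0H$. Suppose a point $R=(R_1,S)$ with $|R_1-S|\le\eta_0S$ is available below $\zeta\le\zeta_0$. Then the triangle with vertices*
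$$
0,\qquad R,\qquad R/2+(0,\varsigma Se^{-C_3/\epsilon}),\qquad\text{where }\varsigma=\operatorname{sign}(\ell_2^*-\ell_1^*),
$$
*is available below $(1-\epsilon)\zeta$. It contains a shelf with $|Q|\le2S$ and half-width $Se^{-C_3/\epsilon}/4$.*

*Proof.* The linear function $D(X)=\varsigma(X_2-SX_1/R_1)$ vanishes on $[0,R]$. For small $\eta_0$ and $\zeta_0$, we have $D(\ell^z)\ge c$ whenever $z\le\zeta_0$.

Fix $z\le(1-\epsilon)\zeta$, and start player 1's account at $R_1/2$. The phase has two parts. Whenever it stops, play moves to the point of $[0,R]$ whose first coordinate is his balance. Nothing depends on $y^2$.

In the first part, the normal type plays $s'$ with probability $\epsilon/\Gamma$ and $s$ otherwise, and player 2 plays myopically. The phase stops after any signal other than $y^-$. The second part begins as soon as $z_t\le\zeta/(2\Gamma)$, if the phase has not stopped. By (5), beliefs remain below $\zeta$, and the first part lasts at most $n\le C/\epsilon$ periods. The second part is reached with probability at least $e^{-C/\epsilon}$. For large $C_3$, the balance stays in $[R_1/4,3R_1/4]$ during the first part.

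In the second part, the players use $\alpha^{z_t}$ and the balance becomes $(X_1-\ell_1^*)/\delta$ regardless of the signal. The phase stops when $X_1<\ell_1^*$ or $z_t>\zeta/\Gamma$. For small $\eta_0$, the balance falls by at least $\ell_1^*/2$ per period and stays nonnegative. Beliefs remain below $\zeta$. By the maximal inequality, they never exceed $\zeta/\Gamma$ with conditional probability at least $1/2$.

Let $\phi_t$ be the amount debited from his account in period $t$. On every path,
$$
R_1/2=\sum_{t<\tau}\delta^t\phi_t+\delta^\tau X_{1,\tau}.\tag{6}
$$
The value $e\in\mathcal E(z)$ of the phase therefore satisfies
$$
e_1=R_1/2,\qquad D(e)=\mathbb E\sum_{t<\tau}\delta^tD(\phi_t,\ell_{2t}),
$$
where $\ell_{2t}$ is her expected stage loss.

The first part contributes at least $-Cn$ to this sum. Each period of the second part has $D(\phi_t,\ell_{2t})=D(\ell^{z_t})\ge c$. When the phase stops because the account is exhausted, (6) shows that these periods have total discount weight at least $cS$. Thus
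$$
D(e)\ge cSe^{-C/\epsilon}-C/\epsilon\ge Se^{-C_3/\epsilon},
$$
where the last step uses $S\ge e^{C_3/\epsilon}$ and a large $C_3$.

Mixing $e$ with $R/2$ gives the third vertex. The horizontal segment from that vertex to $[0,R]$ has length $R_1e^{-C_3/\epsilon}\ge Se^{-C_3/\epsilon}/2$, which gives the shelf. ∎

**Lemma B.4 (An open set).** *There are a disk $B_0$ and $\zeta>0$ such that $HB_0$ is available below $\zeta$ for all $\delta$ close to one.*

*Proof.* Say that level $S$ is *reached at* $\zeta$ if a shelf with $|Q|\le2S$ and $w\ge S^{0.9}$ is available below $\zeta$. By Lemma B.1, we can fix an arbitrarily large $S_0$ that is reached at some $\zeta_*\le\zeta_0$ for all $\delta$ close to one.

Suppose $S\in[S_0,H^{0.6}]$ is reached at $\zeta\le\zeta_*$, and put $\epsilon=20C_3/\log S$. Apply Lemma B.2 with $M=S^{1.6}\le H^{0.96}$. For large $S_0$ its hypotheses hold, and $M\epsilon^2/4\ge S^{1.5}+2S$. So a point $R$ with $R_2=S^{1.5}$ and $|R_1-R_2|\le4S$ is available below $(1-\epsilon)\zeta$. Lemma B.3 turns it into a shelf of half-width $S^{1.45}/4\ge(S^{1.5})^{0.9}$. Hence level $S^{1.5}$ is reached at $(1-\epsilon)^2\zeta$.

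Iterate from $S_0$. The successive values of $\epsilon$ sum to at most $60C_3/\log S_0$, which we may take to be at most $1/4$. Therefore some level in $(H^{0.6},H^{0.9}]$ is reached at $\zeta_*/2$, a threshold that does not depend on $\delta$.

This last shelf has $w^2\ge H^{1.08}$. Lemma B.2, with $M=H/8$ and $\epsilon=1/2$, makes available a point $R=\eta H(1,1)+O(H^{0.9})$ with $R_2=\eta H$, where $\eta=\min\{\eta_0,1/200\}$. Lemma B.3, with $\epsilon=1/2$, then gives a triangle that is available below $\zeta_*/8$. Divided by $H$, this triangle converges to a nondegenerate triangle. Any closed disk in the interior of the limit serves as $B_0$. ∎

### B.3 Expanding the set

From now on, losses and balances are normalized by $H$. Let $\mathcal V$ be the set of $v$ such that, for some $\zeta>0$, the point $Hv$ is available below $\zeta$ for all $\delta$ close to one. This set is convex, and its interior is nonempty by Lemma B.4. A compact subset of its interior lies in the convex hull of finitely many of its points, so common thresholds work for the whole subset.

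Let $V$ be the interior of the set of feasible and individually rational loss vectors. Equilibrium payoffs are individually rational and within $O(z)$ of $F$, so $\operatorname{int}\mathcal V\subseteq V$. We must show equality.

**Step 1: A point of contact.** Suppose equality fails. Slide a small closed disk within $V$, from $\operatorname{int}\mathcal V$ toward a missing point, until it first meets the boundary of $\mathcal V$. This gives an open disk $B\subseteq\operatorname{int}\mathcal V$, of radius $\varrho$, with a boundary point $v\in V\setminus\operatorname{int}\mathcal V$. Let $\nu$ be the outward unit normal to $B$ at $v$. Constants may now depend on $v$, $\nu$, and $\varrho$.

It suffices to find $c_*>0$ such that, for all small $z$ and all $\delta$ close to one, there is an equilibrium loss $v'$ with
$$
\nu\cdot(v'-v)\ge c_*.\tag{7}
$$
Indeed, these points $v'$ are bounded. For a small fixed $\lambda>0$ and all $u$ near $v$, the point $u+\lambda(u-v')$ then lies in a fixed compact subset of $B$. Since $u$ is a convex combination of that point and $v'$, we obtain $v\in\operatorname{int}\mathcal V$, a contradiction.

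**Step 2: Blocks.** We use a block of $T=\lfloor\theta H\rfloor$ periods, for a small fixed $\theta>0$. For $\delta$ close to one, $1-\delta^T\ge\theta/2$. Balances move by at most $C\theta$ during the block. For small $\theta$, the set
$$
\{u:\ |u-v|\le C\theta,\ \nu\cdot(u-v)\le-\theta^{3/2}\}\tag{8}
$$
is a compact subset of $B$, because $2\varrho\theta^{3/2}>C^2\theta^2$. It is therefore available below some $\bar z>0$.

Unless stated otherwise, we cut the block short when the belief exceeds $\bar z/\Gamma$. Terminal beliefs are then at most $\bar z$, and the block is cut short with probability at most $\Gamma z/\bar z$. Below, $o(1)$ refers to $z\to0$ with $\theta$ and $\bar z$ fixed.

**Step 3: The four directions.**

*Case $\nu=(-1,0)$.* Take $v'=0$. Since $v_1>0$, (7) holds.

*Case $\nu=(0,\pm1)$.* The normal type minmaxes player 2 if $\nu_2=1$, and plays his action in her favorite profile if $\nu_2=-1$. Run an account for him starting at $v_1$. She plays myopically, with terminal loss $v_2-\nu_2\theta^{3/2}$. All terminal vectors lie in (8). Because $v$ is interior,
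$$
\nu\cdot(v'-v)\ge c\theta-\theta^{3/2}-o(1).
$$

*Case $\nu=(1,0)$.* Player 2 minmaxes player 1, with an account starting at $v_2$. His terminal loss is $v_1-\theta^{3/2}$. All terminal vectors again lie in (8).

In this case, a public lottery cuts the block short with a probability that is continuous in $z_t$. The probability is zero below $\bar z/(2\Gamma)$ and one above $\bar z/\Gamma$. Consider strategies of the normal type that depend on the history of $y^1$ in the block. Given a conjectured strategy, he faces a finite decision problem whose stopping probabilities are continuous in the conjecture, by full support. Apply Kakutani's theorem to the product, over histories, of his sets of optimal mixed actions. This yields a strategy that is optimal at every history against itself as the conjecture.

Under the normal type, $z_t/(1-z_t)$ is a martingale. So he too expects the block to be cut short with probability $o(1)$. His stage loss is at least his minmax loss, which exceeds $v_1$. Hence $v_1'-v_1\ge c\theta-\theta^{3/2}-o(1)$.

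*Case $\nu_1\nu_2\ne0$.* We enforce a profile on a tangent line, as in Fudenberg, Levine, and Maskin (1994). Choose a pure profile $a$ with $\nu\cdot(\ell(a)-v)>0$, and prescribe it throughout the block. At belief $z_t$, put $\bar\alpha_1=z_ts+(1-z_t)a_1$. Choose bounded functions $\xi_i(y^i)$ with
$$
\mathbb E[\xi_1\mid a_1']=\ell_1(a_1',a_2)-\ell_1(a),\qquad
\mathbb E[\xi_2\mid a_2']=\ell_2(\bar\alpha_1,a_2')-\ell_2(\bar\alpha_1,a_2).
$$
The mean $\bar\xi_1$ of $\xi_1$ under $\bar\alpha_1$ is $O(z_t)$. Update both accounts by $X_t=(1-\delta)\phi+\delta X_{t+1}$, where
$$
\phi_1=\ell_1(a)+\xi_1-\frac{\nu_2}{\nu_1}\xi_2,\qquad
\phi_2=\ell_2(\bar\alpha_1,a_2)+\xi_2-\frac{\nu_1}{\nu_2}(\xi_1-\bar\xi_1).
$$
Each player is indifferent among all actions, and $\nu\cdot\phi=\nu\cdot\ell(a)+O(z_t)$ for every signal. After reducing $\bar z$, we have $\nu\cdot(\phi-v)\ge c$.

Start at $X_0=v+\theta^{3/2}\nu$. A completed block has
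$$
\nu\cdot(X_T-v)\le\theta^{3/2}-c\theta/2\le-\theta^{3/2},
$$
so it ends in (8).

If the block is cut short, end at $X_\tau-(0,\varrho\nu_2)$. This point is within $C\theta$ of $v-(0,\varrho\nu_2)$, whose distance from the center of $B$ is $\varrho|\nu_1|<\varrho$. It is therefore available, after reducing $\bar z$ again. The shift leaves player 1's balance unchanged, and player 2 cannot affect whether or when it occurs. Incentives are preserved, and $v'=X_0+o(1)$.

For small $\theta$, each case gives (7). Hence $\operatorname{int}\mathcal V=V$, which proves Theorem 2. ∎

## C Proof of Proposition 1

Use $L_t$, $\alpha_{it}$, and $\langle\cdot\rangle$ as in Appendix A, and put $\ell_1=g_1(s,b)-g_1\ge0$. Suppose player 2 departs from $b$ with positive probability. Let $L^*$ be the essential infimum of $L_t$ over the dates and public histories with $\alpha_{2t}(b)<1$. Fix $\eta>0$, and condition on such a history with $L_0\le L^*+\eta$.

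Put $\chi_t=1-\alpha_{1t}(s)$. Strict dominance gives
$$
\ell_1(\alpha_{1t},\alpha_{2t})\ge\ell_1(s,\alpha_{2t})+c\chi_t.
$$
Also, $\ell_1(s,\alpha_{2t})=0$ unless $L_t\ge L^*$. Player 1 could imitate $s$, so a change of measure yields
$$
L_0\mathbb E_s\langle\ell_1\rangle\ge L_0\mathbb E_N\langle\ell_1\rangle\ge L^*\mathbb E_s\langle\ell_1\rangle+cL_0\mathbb E_N\langle\chi\rangle.
$$
Hence $L_0\mathbb E_N\langle\chi\rangle\le C\eta$. The normal type has posterior probability at most $L_0$. So the equilibrium probability that player 1 departs from $s$ in period $t$ is at most $C\eta/((1-\delta_1)\delta_1^t)$.

Let $p=\min\pi_2>0$. Under any continuation strategy of player 2, this probability is at most $p^{-t}$ times as large. As $\eta\to0$, her payoff from each continuation strategy therefore converges to her payoff against $s$, uniformly over strategies. For small $\eta$, playing $b$ forever is strictly better than every strategy that begins with another action, a contradiction.

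Thus she always plays $b$. Player 1 can then earn $g_1(s,b)$ by imitating $s$. This is the unique maximum of $g_1$, so he always plays $s$. ∎
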